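\documentclass[10pt]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Vp}{V_{\mathrm{pr}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\title[Stable classification of Laplacian algebras]{Stable classification of Laplacian algebras, with applications to foliations of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify Laplacian algebras in high dimensions. Given a bound on the number of distinct eigenvalues of the Hessians of its elements, a Laplacian algebra with connected leaves arises from one on a space of bounded dimension by two explicit constructions: composition with a Clifford system, and enlargement of a classical matrix factor. Consequently, for every metric space $X$, all closed singular Riemannian foliations of round spheres with leaf space $X$ are built in this way from examples of dimension at most $N(X)$.
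\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The classification problem}
Let $V$ be a Euclidean vector space. A sub-algebra $A\subset\R[V]$ is \emph{Laplacian} if $r^2=|x|^2\in A$ and $\Delta A\subset A$. Its \emph{leaves} are the common level sets of its elements. Mendes and Radeschi \cite{MR20b,MR23}, building on \cite{LR18}, proved that these algebras correspond bijectively to manifold submetries of the unit sphere. The class thus contains the invariant rings of all compact subgroups of $\mathrm O(V)$, and it encodes all singular Riemannian foliations of round spheres with closed leaves.

The main problem is to determine which examples there are besides the homogeneous ones. Classifications are available under strong geometric assumptions: for regular foliations \cite{LW16}, for leaves of dimension at most three \cite{Rad12}, for algebras generated by quadrics \cite{MR20a}, and for isoparametric foliations (see \cite{Tho91,CCJ07,Imm08,Chi20} and their references). In the inhomogeneous cases one always finds a Clifford system \cite{FKM81,Rad14}. We show that in high dimensions this is a general phenomenon, whatever the shape of the leaf space.

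\subsection*{Two constructions}
We use two kinds of quadratic maps $\pi$, defined on a Euclidean space $V_1$.
\begin{itemize}
\item The \emph{Gram map} on the matrix space $V_1=\K^{a\times k}$, where $\K=\R,\mathbb C,\mathbb H$ and $a>k$, is $\pi(x)=M=x^*x$. Its \emph{radial polynomials} are $\tr M^j$, $j\geq1$.
\item Let $P_0,\dots,P_q$ be a Clifford system on $V_1=\R^{2l}$, that is, symmetric matrices with $P_iP_j+P_jP_i=2\delta_{ij}$. Assume $q\geq1$ and $l>q+1$. The \emph{Clifford map} is $\pi(x)=(t,y)$, where $t=|x|^2$ and $y_i=\scal{P_ix,x}$. Its \emph{radial polynomials} are $t$ and $|y|^2$.
\end{itemize}
Each kind produces new Laplacian algebras from old ones. Let $V_0$ be a further Euclidean space, possibly zero.
\begin{itemize}
\item \emph{Stabilization.} Let $A'$ be a Laplacian algebra on $\K^{a\times k}\oplus V_0$ which consists of polynomials in $(M,x_0)$ and contains the radial polynomials. The same polynomials in $(M,x_0)$ form a Laplacian algebra on $\K^{(a+1)\times k}\oplus V_0$.
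\item \emph{Clifford composition.} Let $A'$ be a Laplacian algebra on $\R^{q+1}\oplus V_0$, in the variables $(y,x_0)$, which contains $|y|^2$. Substituting a Clifford map for $(t,y)$ turns $A'[t]$ into a Laplacian algebra on $\R^{2l}\oplus V_0$.
\end{itemize}
For $V_0=0$ the second construction is Radeschi's \cite{Rad14}. For example, stabilizing $\R[|y|^2]$ repeatedly from $\R^2$ to $\R^{q+1}$ and then composing gives the isoparametric hypersurfaces of Ferus, Karcher and M\"unzner.

\subsection*{Stable classification}
Write $H_f$ for the Hessian of $f$, and put
\[ g(A)=\max_{f\in A,\ x\in V}\#\{\text{distinct eigenvalues of }H_f(x)\}. \]
This invariant plays the role of the number of principal curvatures of an isoparametric hypersurface.

\begin{maintheorem}\label{MT:main}
For every $g$ there is a number $N(g)$ with the following property. Every Laplacian algebra $A$ with connected leaves and $g(A)\leq g$ is obtained from a Laplacian algebra with connected leaves, on a space of dimension at most $N(g)$, by finitely many stabilizations and Clifford compositions.
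\end{maintheorem}

\subsection*{Application to leaf spaces}
The metric of the leaf space bounds $g(A)$. So the hypothesis on $g(A)$ disappears when foliations are sorted by their leaf spaces.

\begin{maincor}\label{MC:leafspace}
For every metric space $X$ there is a number $N(X)$ with the following property. Let $\mathcal F$ be a singular Riemannian foliation, or more generally a transnormal system, with closed leaves on a unit sphere of any dimension. If its leaf space is isometric to $X$, then its algebra of basic polynomials is obtained from a Laplacian algebra on a space of dimension at most $N(X)$ by stabilizations and Clifford compositions.
\end{maincor}

When $X$ is an interval of length $\pi/4$, this amounts to the fact that isoparametric hypersurfaces with four principal curvatures and large dimension are of Ferus--Karcher--M\"unzner type. That fact, due to Stolz \cite{Sto99} and Cecil, Chi and Jensen \cite{CCJ07}, is the closest predecessor of Corollary \ref{MC:leafspace} that we know. Our proof uses \cite{CCJ07}, together with Thorbergsson's theorem \cite{Tho91}.

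\subsection*{Application to algebras of bounded degree}
Algebraic data also bound $g(A)$.

\begin{maincor}\label{MC:degree}
Let $A\subset\R[V]$ be a Laplacian algebra with connected leaves, of Krull dimension at most $m$, and generated in degrees at most $d$. Put $N=N(md+1)$.
\begin{enumerate}[(a)]
\item $A$ is obtained from a Laplacian algebra on a space of dimension at most $N$ by stabilizations and at most $m$ Clifford compositions.
\item Suppose that $\dim V>N$, and that the only quadratic forms in $A$ are the multiples of $r^2$. Then $A$ is a Clifford composition with $V_0=0$, or else $V=\K^{a\times k}$ and
\[ \R[V]^{\mathrm U(a,\K)\times \mathrm U(k,\K)}\subset A\subset\R[V]^{\mathrm U(a,\K)}. \]
\end{enumerate}
\end{maincor}

\subsection*{Finding the quadratic map}
Theorem \ref{MT:main} follows by iterating the next result, in which leaves may be disconnected.

\begin{maintheorem}\label{MT:factor}
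For every $g$ there is $N(g)$ such that the following holds. Let $A\subset\R[V]$ be Laplacian, with $g(A)\leq g$ and $\dim V>N(g)$. Then there are an orthogonal splitting $V=V_1\oplus V_0$ and a map $\pi$ on $V_1$, either a Clifford map or a Gram map with $a\geq3k$, such that every element of $A$ is a polynomial in $(\pi(x_1),x_0)$. If the leaves are connected, $A$ contains the radial polynomials of $\pi$.
\end{maintheorem}

The components of $\pi$ need not belong to $A$, which is the main difficulty in finding them. The size of $\dim V$ enters through a statement in linear algebra. Call a linear map $e\mapsto S_e$, from a Euclidean space $U$ to the symmetric endomorphisms of a Euclidean space $W$, \emph{isospectral} if all $S_e$ with $|e|=1$ have the same eigenvalues and multiplicities.

\begin{maintheorem}\label{MT:iso}
For every $g$ there is $n_0$ such that the following holds for $n\geq n_0$. Let $S$ be isospectral, with at most $g$ distinct eigenvalues. If $\dim W\leq n$ and $\dim U=\mu+1\leq n$, where $\mu\geq n/g$, then $\rank S_e<\mu/2$.
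\end{maintheorem}

We do not estimate $N(g)$, and we do not classify the algebras in dimensions below it. We also leave open the following analogue of M\"unzner's theorem \cite{Mun81}. A positive answer would make $N(X)$ depend on $\dim X$ alone.

\begin{question}
Is $g(A)$ bounded in terms of the Krull dimension of $A$?
\end{question}

\subsection*{Sketch of the proofs}
Let $n=\dim V$. A generic Hessian has an eigenvalue of multiplicity $\mu\geq n/g$. The corresponding focal points sweep out a submanifold $\Sigma$ of codimension $\mu+1$, which we call a wall. The normal spheres of $\Sigma$ lie in leaves, so its shape operators are isospectral. By Theorem \ref{MT:iso} they have small rank.

Let $Q$ be the quadratic form which assigns to $\nabla f(x)$ the sum of the squares of the $\mu$-fold eigenvalues of $H_f(x)$. Small rank implies that the gradient of the distance to $\Sigma$ is an eigenvector of $Q$. This distance is an algebraic function, so its conjugates have the same property. They are therefore real, with orthonormal gradients. Their common level sets turn out to be isoparametric, with irreducible factors of type $B_k$. The classification of such submanifolds supplies the map $\pi$, and the curvature spheres show that $A$ factors through it.

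A counterexample to Theorem \ref{MT:iso} would give an approximate orthogonal multiplication between three spaces of comparable, large dimensions. We rule this out by evaluating one contraction of twelve copies of the multiplication tensor in two ways.

\subsection*{Organization of the paper}
Section \ref{S:hess} collects background, bounds $g(A)$, and studies the two constructions. Theorem \ref{MT:iso} is proved in Section \ref{S:iso}, which is independent of the rest. Section \ref{S:walls} constructs the wall, and Section \ref{S:class} completes the proofs of the remaining results.

\section{Laplacian algebras and their Hessians}\label{S:hess}

\subsection{Background}
Let $A\subset\R[V]$ be Laplacian, $n=\dim V$, and let $m$ be the Krull dimension of $A$. We use the following results of Mendes and Radeschi.
\begin{enumerate}[(F1)]
\item $A$ is graded, finitely generated, and closed under $(f,h)\mapsto\scal{\nabla f,\nabla h}$. The leaves are compact, pairwise equidistant submanifolds, and the projection $\sigma:V\to C$ onto the space of leaves is a submetry. Every transnormal system with closed leaves on the unit sphere arises in this way, $C$ being the cone over its leaf space \cite{MR20b,MR23}.
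\item $A$ contains every polynomial that is constant on the leaves \cite{MR23}.
\item A line normal to one leaf is normal to all leaves it meets. The projection to $C$ of such a \emph{horizontal} line is determined by any initial segment of that projection and by the metric of $C$ \cite[Section 3, in particular Proposition 14]{MR20b}.
\end{enumerate}

Let $\nu_x$ be the normal space at $x$ of the leaf through $x$. The \emph{principal stratum} $\Vp$ is the set where the gradients of elements of $A$ span a space of the maximal dimension $m$. It is a Zariski open union of leaves, and on it these gradients span $\nu_x$. Its image in $C$ is a Riemannian manifold, onto which $\sigma$ is a smooth Riemannian submersion.

A smooth function on an open subset of $\Vp$ is \emph{locally basic} if its gradient is normal to the leaves. Locally it is a smooth function of any $m$ elements of $A$ with independent differentials. In particular, its $2$-jet at any point is the $2$-jet of an element of $A$.

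\begin{lemma}\label{L:member}
A polynomial $u$ belongs to $A$ in each of the following cases.
\begin{enumerate}[(a)]
\item The leaves on which $u$ is constant have dense union.
\item $fu\in A$ for some non-zero $f\in A$.
\item The leaves are connected, and $u$ is locally basic on some non-empty open set.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), equidistance makes every leaf a Hausdorff limit of leaves on which $u$ is constant, so (F2) applies. Case (b) reduces to (a). In case (c), the polynomial identities $du\wedge d\rho_1\wedge\dots\wedge d\rho_m=0$, for $\rho_i\in A$, hold everywhere. So $u$ is constant on every leaf in $\Vp$, and (a) applies.
\end{proof}

\subsection{Bounds for $g(A)$}
The next two lemmas read focal points off the quotient, an idea used in \cite{AR15}.

\begin{lemma}\label{L:focal}
Suppose $A$ is generated in degrees at most $d$. Then $g(A)\leq md+1$. Moreover, if $f$ is locally basic, the eigenvalues of $H_f$ and their multiplicities are locally constant along leaves.
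\end{lemma}
\begin{proof}
Let $f$ be locally basic near $x\in\Vp$, and put $\Phi_t(y)=y+t\nabla f(y)$. By (F3), $h\circ\Phi_t$ is locally basic for every $h\in A$. Choose generators $\rho=(\rho_1,\dots,\rho_m)$ with independent differentials at $x$, and write $\rho\circ\Phi_t=F_t\circ\rho$. Then
\[ J(t)=\det dF_t(\rho(x)) \]
is a polynomial of degree at most $md$, with $J(0)=1$.

Suppose $J(t)\neq0$. Then $d\rho$ has rank $m$ at $\Phi_t(x)$, and the kernel of $d\Phi_t(x)$ is tangent to the leaf $L$ through $x$. For $y\in L$ near $x$, (F3) lets us write
\[ \nabla f(y)=\sum_ic_i\nabla\rho_i(\Phi_t(y)). \]
The $c_i$ are determined by the locally basic functions $\partial_t(\rho_j\circ\Phi_t)$ and $\scal{\nabla\rho_i,\nabla\rho_j}\circ\Phi_t$, so they do not depend on $y$. Hence $z\mapsto z-t\sum c_i\nabla\rho_i(z)$ is a left inverse of $\Phi_t|_L$, and $d\Phi_t(x)=1+tH_f(x)$ is invertible.

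Thus the non-zero eigenvalues of $H_f(x)$ lie in $\{-1/t: J(t)=0\}$. This set has at most $md$ elements and is locally constant along $L$. Both claims follow from the continuity of eigenvalues and the density of $\Vp$.
\end{proof}

\begin{lemma}\label{L:metric}
With $A,m,d$ as above, let $A'\subset\R[V']$ be a Laplacian algebra whose space of leaves is isometric to $C$. Then $g(A')\leq md+1$.
\end{lemma}
\begin{proof}
Let $\sigma':V'\to C$ be the projection and $f'\in A'$. By density it suffices to consider $H_{f'}(x')$ for $x'\in\Vp'$ with $\sigma'(x')=\sigma(x)$, $x\in\Vp$. Near this point the two smooth structures on $C$ agree, by the Myers--Steenrod theorem. Let $f$ be the locally basic function near $x$ that induces the same function on $C$ as $f'$. By (F3), $\Phi_t$ and $\Phi_t'=\mathrm{id}+t\nabla f'$ induce the same map $\bar\Phi_t$ near $\sigma(x)$.

Suppose $J(t)\neq0$. Then $\bar\Phi_t$ is a local diffeomorphism into $\sigma(\Vp)$. Define a smooth vector field on its image by $\bar Z\circ\bar\Phi_t=\partial_t\bar\Phi_t$. Over the Riemannian manifold $\sigma(\Vp)$, the submetry $\sigma'$ is a $C^{1,1}$ Riemannian submersion \cite{BG00,KL22}. So the horizontal lift $Z$ of $\bar Z$ is locally Lipschitz. Since $\mathrm{id}-tZ$ is a left inverse of $\Phi'_t$ near $x'$, the matrix $1+tH_{f'}(x')$ is invertible. Conclude as before.
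\end{proof}

\subsection{The two constructions}\label{SS:constr}
Gram and Clifford maps are proper and have connected fibers. Their images are the cone of positive semidefinite Hermitian matrices and the cone $\{|y|\leq t\}$, respectively; see \cite{Rad14} for the latter. The components of $\pi$ and the linear functions on $V_0$ generate a Laplacian algebra. By Lemma \ref{L:member}(a), a polynomial which is constant on a dense family of fibers of $\pi\times\mathrm{id}$ is a polynomial in $(\pi,x_0)$.

\begin{lemma}\label{L:constr}
Stabilization and Clifford composition produce Laplacian algebras. Conversely, let $A$ be a Laplacian algebra on $V_1\oplus V_0$ which consists of polynomials in $(\pi,x_0)$ and contains the radial polynomials. In the Gram case assume $a>k+1$. Then $A$ is a stabilization, respectively a Clifford composition, of a Laplacian algebra $A'$ with $g(A')\leq g(A)$. If $A$ has connected leaves, so does $A'$.
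\end{lemma}
\begin{proof}
\emph{Gram maps.} For $f=h(M,x_0)$ put $\partial f=\frac{d}{ds}\big|_{s=0}h(M+sI,x_0)$. Let $\det M$ denote the product of the eigenvalues of $M$, a polynomial in the radial polynomials. Since $\nabla\log\det M=2x_1M^{-1}$,
\[ 4\det M\cdot\partial f=\scal{\nabla f,\nabla\det M}. \]
By Lemma \ref{L:member}(b), $\partial$ preserves each Laplacian algebra under consideration. Adding a row $w$ replaces $M$ by $M+w^*w$. Evaluating at $w=0$, we see that this changes $\Delta$, as an operator on polynomials in $(M,x_0)$, by $2(\dim_\R\K)\partial$. So a row may be added or deleted without losing the Laplacian property.

Let $A'$ be obtained by deleting a row. Along $\{w=0\}$, the Hessian of $f\in A$ preserves the subspace $\{w=0\}$, because $f$ is even in $w$. Hence $g(A')\leq g(A)$.

\emph{Clifford maps.} We have $\Delta y_i=0$ and
\[ |\nabla t|^2=4t,\qquad\scal{\nabla t,\nabla y_i}=4y_i,\qquad\scal{\nabla y_i,\nabla y_j}=4t\delta_{ij}. \]
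Put $\mathcal E=t\partial_t+y\cdot\partial_y$. For $h=h(t,y,x_0)$ and $h'=h'(y,x_0)$ it follows that
\begin{gather}
\scal{\nabla t,\nabla h}=4\mathcal Eh,\qquad
\scal{\nabla|y|^2,\nabla h}=8t\,\mathcal Eh+8(|y|^2-t^2)\partial_th,\label{E:cl1}\\
\Delta h'=4t\,\Delta_yh'+\Delta_{x_0}h'.\label{E:cl2}
\end{gather}
A Laplacian algebra $A'$ containing $|y|^2$ is preserved by $y\cdot\partial_y$, hence by $\Delta_y$ and $\Delta_{x_0}$ separately. The formulas then show that $A'[t]$ is Laplacian.

Conversely, \eqref{E:cl1} and Lemma \ref{L:member}(b) show that $\mathcal E$ and $\partial_t$ preserve $A$. By Taylor's formula in $t$, we get $A=A'[t]$ with $A'=A\cap\R[y,x_0]$. This algebra contains $|y|^2$ and $|x_0|^2$, and is Laplacian by \eqref{E:cl2}.

Fix $h'\in A'$ and a point $(y,x_0)$. For large $R$ choose $x_1$ with $\pi(x_1)=(R^2,2Ry)$. As $A'$ is graded in $y$, the polynomial $h'(\,\cdot\,/2R,\,\cdot\,)$ defines an element $f\in A$. The vectors $P_ix_1/R$ are orthonormal, so in a suitable orthonormal basis
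\[ H_f(x_1,x_0)=\big(H_{h'}(y,x_0)\oplus0\big)+O(1/R). \]
Hence $g(A')\leq g(A)$.

Finally, in the Clifford case each leaf of $A'$ is a continuous image of a leaf of $A$. In the Gram case it is the preimage of such an image under a proper map with connected fibers. This proves the last claim.
\end{proof}

\section{Isospectral families}\label{S:iso}
The goal of this section is Theorem \ref{MT:iso}. The tool is Proposition \ref{P:hurwitz}, an approximate statement in the spirit of Hurwitz's restrictions on compositions of quadratic forms (see \cite{Sha00}). Tensor networks and partial transposition are standard devices, familiar from quantum information theory. Throughout, $\|\cdot\|$ is the Euclidean (Hilbert--Schmidt) norm of a tensor.

\subsection{Networks}
Let $X_1,X_2,X_3$ be Euclidean spaces of dimension at most $n$. A tensor in $X_1\otimes X_2\otimes X_3$ is \emph{$c$-bounded} if the three maps $X_i\to X_j\otimes X_k$ that it defines have operator norm at most $c$.

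In a \emph{network}, each of finitely many vertices carries such a tensor, and three half-edges with colors $1,2,3$. Some half-edges of equal color are paired to form edges. The others are called \emph{legs}. Contracting along the edges gives a tensor with one index for each leg.

\begin{lemma}\label{L:network}
A connected network with at least one leg and with $v$ vertices, all $c$-bounded, has norm at most $c^v\sqrt n$.
\end{lemma}
\begin{proof}
This is clear for $v=1$. For $v>1$, it suffices to find a vertex with a leg whose deletion leaves the network connected. Indeed, putting that vertex back amounts to applying a map $X_i\to X_j\otimes X_k$ or its adjoint, so induction applies.

If there is no bridge, take any vertex with a leg. Otherwise, among the sides of all bridges choose one, $\mathcal S$, with the fewest vertices. It contains no bridge. For each color, the number of half-edges of $\mathcal S$ not paired within $\mathcal S$ has the parity of $|\mathcal S|$. So the bridge cannot account for all of them, and we may take a vertex of $\mathcal S$ with a leg.

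In both cases the chosen vertex meets at most two edges and at most one bridge. Thus it either meets only one edge, or its two edges lie on a cycle. Its deletion does not disconnect the network.
\end{proof}

We apply this to sequences of networks of fixed shape with uniformly bounded vertices, as $n\to\infty$. By the Cauchy--Schwarz inequality we have the following \emph{replacement rule}. In a network without legs, consider a sub-network with legs whose complement is connected. Changing its tensor by $o(\sqrt n)$ changes the value of the network by $o(n)$.

\subsection{An approximate Hurwitz obstruction}
Regard $\tau\in X_1\otimes X_2\otimes X_3$ as a map $X_1\otimes X_2\to X_3$. Let $G=\tau^T\tau$, and let $G^\Gamma$ be its partial transpose:
\[ G_{ab,a'b'}=\sum_c\tau_{abc}\tau_{a'b'c},\qquad G^\Gamma_{ab,a'b'}=G_{a'b,ab'}. \]
Each is a connected network with two vertices. The tensor $\frac12(G+G^\Gamma)$ represents the biquadratic form $|\tau(x\otimes y)|^2$.

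\begin{proposition}\label{P:hurwitz}
For a sequence of $1$-bounded tensors $\tau$ with $n\to\infty$, if $\|G+G^\Gamma\|=o(\sqrt n)$, then $\|\tau\|^2=o(n)$.
\end{proposition}
\begin{proof}
Consider the complete bipartite graph on vertices $v_1,v_2,v_3$ and $w_1,w_2,w_3$. Give the edge $v_iw_j$ the color $-(i+j)$ modulo $3$. This is $i$ if $i=j$, and the third color otherwise. Let $K(\alpha,\beta)$ be the value of the network with $\alpha$ at each $v_i$ and $\beta$ at each $w_j$. Writing out the indices, and then applying the replacement rule three times, gives
\begin{equation}\label{E:K1}
K(\tau,\tau)=\sum\ \prod_{i\in\mathbb Z/3}\tau_{a_{i+1}b_ic_i}\tau_{a_ib_{i+1}c_i}=\tr\big((G^\Gamma)^3\big)=-\tr G^3+o(n).
\end{equation}

\emph{Step 1: inserting triangles.} The tensor $\tau'=\tau G^\Gamma$ is a triangle of copies of $\tau$:
\[ \tau'_{abc}=\sum_{a',b',c'}\tau_{ab'c'}\,\tau_{a'bc'}\,\tau_{a'b'c}. \]
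Put $D=\tau\tau^T$. Then $\tau'+D\tau=\tau(G^\Gamma+G)$ has norm $o(\sqrt n)$.

Fix $\theta\in(0,1)$. Let $P$ be the spectral projection of $D$ for $[\theta,1]$, and let $\beta=D^{-1}P\tau$, the inverse being taken on the image of $P$. This tensor is $\theta^{-1}$-bounded. The replacement rule gives
\begin{equation}\label{E:K2}
K(\tau',\beta)=-K(D\tau,\beta)+o(n)=-K(\tau,P\tau)+o(n).
\end{equation}
Here we moved $D$ across each edge of color $3$. Since $\|\tau-P\tau\|^2\leq\theta n$, Lemma \ref{L:network} also gives
\begin{equation}\label{E:K3}
|K(\tau,P\tau)-K(\tau,\tau)|\leq3\sqrt\theta\,n.
\end{equation}

\emph{Step 2: regrouping.} View $K(\tau',\beta)$ as a network with twelve vertices. In the triangle at $v_i$, let $v_i^k$ be the vertex whose outer edge has color $k$. For $\{i,j,k\}=\{1,2,3\}$, let $B_j$ be the connected sub-network with vertices $w_j,v_i^k,v_k^i$. The vertices left over are $v_1^1,v_2^2,v_3^3$. The edges outside the $B_j$ are as follows:
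\begin{itemize}
\item each $v_i^i$ is joined to each $B_j$ by one edge, of color $j$;
\item any two of the $B_j$ are joined by one edge.
\end{itemize}
Let $\mathcal W$ be the complement of $B_3$. Then $|K(\tau',\beta)|\leq\|\mathcal W\|\,\|B_3\|$ and $\|B_3\|=O(\sqrt n)$.

\emph{Step 3: $\|\mathcal W\|^2=o(n)$.} Cut the edge between $B_1$ and $B_2$, which has color $3$, and insert the same vector $z\in X_3$ at both ends. Call the result $\mathcal W(z)$. For a standard Gaussian $z$ we have $\mathcal W=\E\,\mathcal W(z)$, so $\|\mathcal W\|^2\leq\E\|\mathcal W(z)\|^2$.

With $z$ inserted, $B_1$ and $B_2$ become linear maps $B_1(z):X_2\to X_1^{\otimes3}$ and $B_2(z):X_1\to X_2^{\otimes3}$. Put $R_j=B_j(z)B_j(z)^T$. As $R_1$ is symmetric,
\[ \|\mathcal W(z)\|^2=\tr\big(G^{\otimes3}(R_1\otimes R_2)\big)=\tr\big((G^\Gamma)^{\otimes3}(R_1\otimes R_2)\big). \]
By the formula for fourth moments of a Gaussian, the expectation of the last expression is a sum of three networks without legs. In these, every factor $G^\Gamma$ (or $G$) is joined to both copies of $B_1$ and both copies of $B_2$. So the complement of any one factor is connected. We may therefore replace the three factors $G^\Gamma$ by $-G$, one at a time. This yields
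\[ \E\|\mathcal W(z)\|^2=-\E\|\mathcal W(z)\|^2+o(n), \]
which proves the claim of this step.

Consequently $K(\tau',\beta)=o(n)$. By \eqref{E:K1}--\eqref{E:K3}, $\tr G^3\leq3\sqrt\theta\,n+o(n)$ for every $\theta$, so $\tr G^3=o(n)$. Since $G$ is positive semidefinite of rank at most $n$, H\"older's inequality gives $\|\tau\|^6=(\tr G)^3\leq n^2\tr G^3=o(n^3)$.
\end{proof}

\subsection{Isospectral families have small rank}
\begin{proof}[Proof of Theorem \ref{MT:iso}]
Suppose there is a sequence of counterexamples with $n\to\infty$. The spectrum is symmetric about $0$, because $S_{-e}=-S_e$. Pass to a subsequence on which the number of distinct eigenvalues is constant and, listing them in order, each multiplicity divided by $n$ converges.

Since $\rank S_e\geq n/(2g)$, some positive eigenvalue has a non-zero limit. Rescale $S$ so that the largest such eigenvalue is $1$. Fix a unit vector $e$, and put $Y=\ker(S_e-1)$. Then $\dim Y/n$ is bounded away from zero, while the eigenvalues outside $[-1,1]$ have total multiplicity $\ell=o(n)$.

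For a unit vector $x\perp e$, let $\Pi(\theta)$ be the projection onto the $1$-eigenspace of $S(\theta)=\cos\theta\,S_e+\sin\theta\,S_x$. Its derivative $\dot\Pi_x$ at $\theta=0$ extends linearly in $x$. By Lagrange interpolation, $\Pi(\theta)$ is a trigonometric polynomial of degree less than $g$. Bernstein's inequality gives $|\dot\Pi_xy|\leq g|x||y|$. Differentiating $(S(\theta)-1)\Pi(\theta)=0$ once and twice, we find for $y\in Y$ that
\[ S_xy=(1-S_e)\dot\Pi_xy,\qquad 2\scal{S_x\dot\Pi_xy,y}=|x|^2|y|^2. \]
Hence
\begin{equation}\label{E:weyl}
2\scal{(1-S_e)\dot\Pi_xy,\dot\Pi_xy}=|x|^2|y|^2\qquad(x\in e^\perp,\ y\in Y).
\end{equation}

Let $R$ equal $\sqrt{2(1-S_e)}$ on the eigenspaces with eigenvalue in $[-1,1]$, and $0$ on the others. Define $T:e^\perp\otimes Y\to W$ by $T(x\otimes y)=R\dot\Pi_xy$. Then $|T(x\otimes y)|\leq2g|x||y|$, so $\tau=T/(2g\sqrt n)$ is $1$-bounded.

By \eqref{E:weyl}, the quadratic form $F_x(y)=|T(x\otimes y)|^2-|x|^2|y|^2$ on $Y$ has rank at most $\ell$. Its eigenvalues lie in $[-|x|^2,4g^2|x|^2]$. Taking traces,
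\begin{equation}\label{E:big}
\|T\|^2\geq\mu(\dim Y-\ell).
\end{equation}

On the other hand, the tensor $F=\frac12\big(T^TT+(T^TT)^\Gamma\big)-1$ is symmetric in its two $x$-indices and in its two $y$-indices, and its contraction with $x\otimes x$ is $F_x$. For a symmetric matrix $B$ and a standard Gaussian $x$, one has $\E\scal{Bx,x}^2\geq2\|B\|^2$. Therefore
\[ 2\|F\|^2\leq\E\|F_x\|^2\leq16g^4\ell\,\E|x|^4=o(n^3). \]
The identity of $e^\perp\otimes Y$ has norm at most $n$. So $G=\tau^T\tau$ satisfies $\|G+G^\Gamma\|=o(\sqrt n)$. Proposition \ref{P:hurwitz} gives $\|T\|^2=o(n^2)$, contradicting \eqref{E:big}.
\end{proof}

\section{Walls}\label{S:walls}
From now on $A\subset\R[V]$ is Laplacian, with $g(A)\leq g$ and
\[ n=\dim V>N(g):=\max\{n_0,12g\}, \]
where $n_0$ is given by Theorem \ref{MT:iso}.

\subsection{Eigenvalues of maximal multiplicity}
Let $A$ be generated in degrees at most $d$, and let $\mathsf A$ be the space of its elements of degree at most $2d$. At each point of $\Vp$, the space $\mathsf A$ realizes all $2$-jets of locally basic functions. As a polynomial in $(t,x,f)\in\R\times V\times\mathsf A$, write
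\[ \det(t-H_f(x))=\prod_jp_j(t;x,f)^j, \]
with the $p_j$ square-free, pairwise coprime, and monic in $t$. They are homogeneous in $(t,f)$. Let $\mu$ be the largest index with $p_\mu\neq1$, and put $p=p_\mu$.

Call $(x,f)$ \emph{generic} if $x\in\Vp$ and $\prod_j p_j$ has simple roots in $t$. This is an open and dense condition. For generic pairs, the roots of $p$ are exactly the eigenvalues of $H_f(x)$ of the maximal multiplicity $\mu$. In particular, $\mu\geq n/g>12$.

\begin{lemma}\label{L:vertical}
For generic $(x,f)$, each $\mu$-dimensional eigenspace $E$ of $H_f(x)$ is tangent to the leaf. For $x\in\Vp$, the polynomial $p(t;x,f)$ depends on $f$ only through $\nabla f(x)$.
\end{lemma}
\begin{proof}
Given $\zeta\in\nu_x$, take $h\in A$ of degree at most $d$ with $h(x)=0$ and $\nabla h(x)=\zeta$. Replacing $f$ by $f+\epsilon h^2$ adds $2\epsilon\zeta\zeta^T$ to the Hessian. For small $\epsilon$ the eigenvalue does not split, so the compression of $\zeta\zeta^T$ to $E$ is scalar. As $\dim E\geq2$, this forces $\zeta\perp E$.

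If $f_0\in\mathsf A$ and $\nabla f_0(x)=0$, then $H_{f_0}(x)$ vanishes on the tangent space of the leaf. So for small such $f_0$, replacing $f$ by $f+f_0$ does not change the roots of $p$. The second claim follows because $p$ is a polynomial and generic pairs are dense.
\end{proof}

We may therefore write $p(t;x,\xi)$ for $(x,\xi)$ in the $(n+m)$-dimensional manifold
\[ \mathcal Z=\{(x,\xi):x\in\Vp,\ \xi\in\nu_x\}. \]
By homogeneity, the sum of the squares of the roots of $p(t;x,\xi)$ is a quadratic form $\scal{Q_x\xi,\xi}$ on $\nu_x$. Extend $Q_x$ by zero to a symmetric endomorphism of $V$. It depends rationally on $x$.

\subsection{Construction of a wall}
Recall that \emph{Nash} means real analytic and semialgebraic.

\begin{lemma}\label{L:wall}
There is a Nash submanifold $\Sigma\subset V$ of codimension $\mu+1$ with the following properties. The spaces $\nu_z$, for $z\in\Sigma$, form a smooth bundle of rank $m+\mu$, and $\nu_z$ contains $U_z=(T_z\Sigma)^\perp$. Moreover, with $\SO(U_z)$ acting trivially on $U_z^\perp$,
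\begin{equation}\label{E:spheres}
h(z+\gamma\xi)=h(z+\xi)\qquad\text{for all }h\in A,\ \xi\in\nu_z,\ \gamma\in\SO(U_z).
\end{equation}
\end{lemma}
\begin{proof}
Adding a multiple of $r^2$ to $f$ shifts all eigenvalues, so there is a generic pair for which $1$ is a root of $p$. This root is simple, and roots are homogeneous of degree one in $\xi$. So locally the equation $p(1;x,\xi)=0$ defines a Nash hypersurface $\mathcal Y\subset\mathcal Z$, transverse to the direction $(0,\xi)$.

Shrink $\mathcal Y$ so that each of its points is $(x,\nabla f(x))$ for a generic pair $(x,f)$, and so that $\Psi(x,\xi)=x-\xi$ restricts to a submersion of $\mathcal Y$ onto a Nash submanifold $\Sigma$. Fix any $(x,\xi)\in\mathcal Y$, and such an $f$. Put $z=x-\xi$ and $E=\ker(1-H_f(x))$.

The tangent space of $\mathcal Z$ consists of the vectors $(v,H_fv+\zeta)$ with $v\in V$ and $\zeta\in\nu_x$. By Lemma \ref{L:vertical}, its image under $d\Psi$ is $E^\perp$. Hence $T_z\Sigma+\R\xi=E^\perp$. Thus $E\subset U_z$, and $\dim U_z$ is $\mu$ or $\mu+1$.

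Let $L$ be a small neighborhood of $x$ in its leaf. By Lemma \ref{L:focal}, $(y,\nabla f(y))\in\mathcal Y$ for $y\in L$, and the map $y\mapsto y-\nabla f(y)$ has constant rank $n-m-\mu$ on $L$. By (F3) its image lies in the leaf through $z$. So
\begin{equation}\label{E:dim}
\dim\nu_z\leq m+\mu.
\end{equation}

The fiber $F$ of this map through $x$ has dimension $\mu$. All its tangent spaces lie in $U_z$, so $F\subset x+U_z$ near $x$. It also lies in the sphere of radius $|\xi|$ about $z$, so it cannot be open in $x+U_z$. Therefore $\dim U_z=\mu+1$, and near $x$ the fiber $F$ is open in the round sphere $z+\SO(U_z)\xi$.

Now $\mathcal Y_z=\{\xi':(z+\xi',\xi')\in\mathcal Y\}$ is a manifold of dimension $m+\mu$, contained in $\nu_z$ by (F3). By \eqref{E:dim} it is open in $\nu_z$. This gives the claim about the bundle. Since $F-z\subset\nu_z$, we also get $U_z\subset\nu_z$. Finally, for $h\in A$, we have shown that $\mathfrak{so}(U_z)$ annihilates the polynomial $h(z+\,\cdot\,)$ at every point of $\mathcal Y_z$. So it does so on all of $\nu_z$, which is \eqref{E:spheres}.
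\end{proof}

\subsection{The distance to the wall}
Shrink $\Sigma$ so that it has a tubular neighborhood of constant radius. Write the points of the tube as $x=z+e$, with $z\in\Sigma$ and $e\in U_z$. Define the Nash function $\phi(x)=\frac12|e|^2$.

\begin{proposition}\label{P:phi}
At the points of the tube that lie in $\Vp\setminus\Sigma$, the following hold.
\begin{enumerate}[(a)]
\item $\scal{\nabla\phi,\nabla\phi}=2\phi=\scal{x,\nabla\phi}$.
\item $\ker(H_\phi-1)\cap(\nabla\phi)^\perp$ has dimension $\mu$ and is annihilated by $dh$ for all $h\in A$.
\item $\rank H_\phi<\mu+1+\mu/2$.
\item $2\phi\,Q_x\nabla\phi=\nabla\phi$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\nabla\phi(x)=e$, so $\phi$ is locally basic by (F3). Applying \eqref{E:spheres} to $r^2$ gives $z\perp U_z$, which proves (a).

Let $S_e$ be the shape operator of $\Sigma$ at $z$. Then $H_\phi(x)$ is the identity on $U_z$, and equals $-S_e(1-S_e)^{-1}$ on $T_z\Sigma$. Hence $\ker(H_\phi-1)=U_z$, and (b) follows from \eqref{E:spheres}.

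The sphere $z+\SO(U_z)e$ lies in one leaf of $\Vp$. By Lemma \ref{L:focal}, the shape operators at $z$ are isospectral. They have at most $g$ distinct eigenvalues, because $H_\phi(x)$ is the Hessian at $x$ of an element of $A$. Theorem \ref{MT:iso} gives $\rank S_e<\mu/2$, which is (c).

For (d), consider the map
\[ (z',\xi,s)\longmapsto(z'+s\xi,\xi)\in\mathcal Z,\qquad z'\in\Sigma,\ \xi\in\nu_{z'},\ s\in\R. \]
It is an immersion at $(z,e,1)$, because $e\notin T_z\Sigma$. Both sides have dimension $n+m$, so it is a local diffeomorphism there. We claim that $1/s$ is a root of $p(t;z'+s\xi,\xi)$.

By continuity we may assume that $\xi=\nabla f(z'+s\xi)$ for a generic pair. Then
\[ \nabla f(z'+s\gamma\xi)=\gamma\xi\qquad\text{for all }\gamma\in\SO(U_{z'}). \]
Indeed, both sides are normal to the leaf, and by \eqref{E:spheres} their inner products with $\nabla h(z'+s\gamma\xi)$, for $h\in A$, do not depend on $\gamma$. Differentiating in $\gamma$ shows that $1/s$ is an eigenvalue of $H_f$ of multiplicity at least $\mu$. The claim follows.

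In particular, $1$ is a root of $p(t;x,e)$. The $\mu$-th power of this polynomial divides the characteristic polynomial of $H_\phi(x)$. The eigenvalue $1$ has multiplicity $\mu+1<2\mu$, and the other non-zero eigenvalues have multiplicity less than $\mu$. So $1$ is a simple root, and all other roots are $0$.

Let $\zeta\in\nu_x$. For small $\epsilon$ write $x=z(\epsilon)+s(\epsilon)(e+\epsilon\zeta)$, using the local diffeomorphism. Differentiating and pairing with $e$ gives $s'(0)=-\scal{\zeta,e}/|e|^2$. One root of $p(t;x,e+\epsilon\zeta)$ is $1/s(\epsilon)$. The others are eigenvalues near $0$ of a symmetric $O(\epsilon)$-perturbation of $H_\phi(x)$, so they are $O(\epsilon)$. Summing squares,
\[ \scal{Q_x(e+\epsilon\zeta),e+\epsilon\zeta}=1+2\epsilon\scal{\zeta,e}/|e|^2+O(\epsilon^2). \]
Thus $Q_xe=e/|e|^2$, which is (d).
\end{proof}

\section{The classification}\label{S:class}

\subsection{Conjugates of the distance function}
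Restrict $\phi$ to a connected open set on which Proposition \ref{P:phi} holds. It is algebraic over the field $\R(V)$, say of degree $s$. Outside an algebraic hypersurface, the roots of its minimal polynomial are locally given by distinct, nowhere vanishing analytic functions $\phi_1,\dots,\phi_s$, a priori complex valued.

Partial derivatives extend uniquely to the field $\R(V)(\phi)$, and (a)--(d) of Proposition \ref{P:phi} are identities and rank conditions over this field. Hence they hold for every $\phi_i$, with the inner product extended bilinearly, on the complement $\Omega\subset\Vp$ of a larger algebraic hypersurface.

By (a) and (d), $\nabla\phi_i$ is an eigenvector of the real symmetric matrix $Q_x$, with eigenvalue $1/(2\phi_i)$. So each $\phi_i$ is real, and then positive by (a). The eigenvalues are distinct, so the gradients are mutually orthogonal. They lie in the image of $Q_x$, so the $\phi_i$ are locally basic. Put
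\[ \delta_i=\sqrt{2\phi_i},\qquad\delta=(\delta_1,\dots,\delta_s),\qquad u_i=\nabla\delta_i,\qquad T_i=H_{\delta_i}. \]
The $u_i$ are orthonormal. For $c\in\R^s$ write $u_c=\sum c_iu_i$ and $T_c=\sum c_iT_i$.

Let $B_s$ be the group of signed permutations of the standard basis $\varepsilon_1,\dots,\varepsilon_s$ of $\R^s$. Its \emph{mirrors} are the hyperplanes $\alpha^\perp$, where $\alpha$ is one of the \emph{roots} $\varepsilon_i$ or $\varepsilon_i\pm\varepsilon_j$ ($i<j$). Recall that a submanifold of $V$ is \emph{isoparametric} if its normal bundle is flat and its principal curvatures along parallel normal fields are constant.

\begin{proposition}\label{P:isopar}
The $T_i$ commute and annihilate all $u_j$. Each non-zero joint eigenvalue of $(T_1,\dots,T_s)$ equals $\alpha/\scal{\alpha,\delta}$ for a root $\alpha$. In particular, the local level sets of $\delta$ are parallel isoparametric submanifolds.
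\end{proposition}
\begin{proof}
The gradient field $u_c$ has constant length, so its integral curves are lines. Hence, for small $c$,
\begin{equation}\label{E:section}
\delta(x+u_c(x))=\delta(x)+c.
\end{equation}
Differentiating in $c$ gives $\scal{u_j(x+u_c(x)),u_j(x)}=1$, so $u_j(x+u_c(x))=u_j(x)$. Differentiating this in $c$ and in $x$ gives $T_ju_i=0$ and
\[ T_j(x+u_c(x))=T_j(x)(1+T_c(x))^{-1}. \]
The left side is symmetric, so the $T_j$ commute.

The map $[\delta]:\Omega\to\R^s/B_s$ is globally defined, and is encoded by the elementary symmetric functions of the $\phi_i$, which are rational. So \eqref{E:section} holds modulo $B_s$ for every $c$ with $x+u_c(x)\in\Omega$.

Moreover, $[\delta]$ is $1$-Lipschitz. Indeed, a segment with endpoints in $\Omega$ leaves $\Omega$ at finitely many points, and away from these $[\delta]$ moves with speed at most $1$. The symmetric functions are therefore bounded rational functions on the segment, and extend continuously.

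Let $\varrho(b)$ be the distance from $b\in\R^s$ to the union of the mirrors. We claim that
\begin{equation}\label{E:bound}
|\lambda|\leq1/\varrho(\delta(x))\qquad\text{for every eigenvalue $\lambda$ of $T_j(x)$, }x\in\Omega.
\end{equation}
Let $|t|<\varrho(\delta(x))$ and $x+tu_j(x)\in\Omega$; the second condition excludes finitely many $t$. The points $\delta(x)$ and $\delta(x)+t\varepsilon_j$ lie in the same chamber, so their distance in $\R^s/B_s$ is $|t|$. Thus $|y-x-tu_j(x)|\geq|t|$ for all $y$ in the level set through $x$, with equality at $y=x$. The second derivative test gives $1+tT_j(x)\geq0$, and \eqref{E:bound} follows.

Now fix $x$. For generic $c\in\R^s$, the map $\psi(y)=y+u_c(y)$ is a local diffeomorphism at $x$, and $\psi(x)\in\Omega$. Label the branches $\tilde\delta_j$ near $\psi(x)$ so that $\tilde\delta_j\circ\psi=\pm(\delta_j+c_j)$. Since $d\psi=1+T_c$ fixes $u_j$, we get $\nabla\tilde\delta_j\circ\psi=\pm u_j$. So the Hessian of $\tilde\delta_j$ at $\psi(x)$ is $\pm T_j(x)(1+T_c(x))^{-1}$.

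Let $w\in\R^s$ be a non-zero joint eigenvalue at $x$. Applying \eqref{E:bound} at $\psi(x)$ gives
\[ |w_j|\,\varrho(\delta(x)+c)\leq|1+\scal{c,w}|\qquad(j=1,\dots,s) \]
for generic $c$, hence for all $c$. So the hyperplane $\{b:1+\scal{b-\delta(x),w}=0\}$ lies in the union of the mirrors. It is therefore a mirror $\alpha^\perp$, which means $w=\alpha/\scal{\alpha,\delta(x)}$.

Along a level set, the $u_i$ thus form a parallel normal frame. The principal curvatures are continuous and take finitely many values, so they are locally constant.
\end{proof}

\subsection{Isoparametric submanifolds}
We quote the following results; see also \cite{BCO16}.
\begin{enumerate}[(T1)]
\item A connected isoparametric submanifold of $V$ is an open part of a complete one \cite{Ter87}. The reflections in the focal hyperplanes of an affine normal space generate a finite Coxeter group, which permutes these hyperplanes and preserves their multiplicities. Suppose the focal hyperplanes meet in a single point. Then the submanifold is the product of a Euclidean space and of full, compact, irreducible isoparametric submanifolds of spheres, one for each irreducible factor of the group \cite{Ter85}.
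\item A full, compact, irreducible isoparametric submanifold of codimension at least three in Euclidean space is a principal orbit of the isotropy representation of a symmetric space \cite{Tho91}.
\item An isoparametric hypersurface of a sphere with four principal curvatures, whose multiplicities satisfy $m_2\geq2m_1-1$, is a level set of $\sum_i\scal{P_ix,x}^2$ for a Clifford system $P_0,\dots,P_q$ on $\R^{2l}$ \cite{CCJ07,Imm08}. The multiplicities of such a level set are $q$ and $l-q-1$ \cite{FKM81}.
\end{enumerate}

\subsection{The quadratic map}
\begin{proof}[Proof of Theorem \ref{MT:factor}]
Let $\mathcal M$ be the complete isoparametric submanifold extending a local level set of $\delta$. Parametrize its affine normal space at $x$ by $b\mapsto x+u_{b-\delta(x)}(x)$. By Proposition \ref{P:isopar}, the focal hyperplanes are mirrors of $B_s$. Let $E_\alpha$ be the curvature distribution belonging to $\alpha^\perp$, understood to be zero if that mirror does not occur.

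The matrix $H_{\phi_i}=u_iu_i^T+\delta_iT_i$ acts on $E_\alpha$ by the scalar $\delta_i\alpha_i/\scal{\alpha,\delta}$. This equals $1$ exactly when $\alpha=\varepsilon_i$. By Proposition \ref{P:phi}(b), each $E_{\varepsilon_i}$ has dimension $\mu$ and is annihilated by $dh$ for all $h\in A$. In particular, the Coxeter group contains all sign changes, so its irreducible factors are groups $B_k$ acting on blocks of coordinates.

Apply (T1). The point $b=0$ of the affine normal space has, in each compact factor, the center of that factor as its component. By Proposition \ref{P:phi}(a), this point is orthogonal to all normal vectors at $x$. In particular it is orthogonal to the radius vector of each factor. As $x$ varies, these radius vectors span the spaces of the factors. So all the centers are at the origin.

Choose one compact factor $\mathcal M_1\subset V_1$, with group $B_k$ acting, say, on the first $k$ coordinates. Put $V_0=V_1^\perp$. The union of the regular parallel manifolds of $\mathcal M_1$ is a connected, dense open subset of $V_1$, on which $E_{\varepsilon_1},\dots,E_{\varepsilon_k}$ extend analytically. By analytic continuation:
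\begin{equation}\tag{$*$}\label{E:const}
\parbox{0.8\textwidth}{for every $h\in A$ and $x_0\in V_0$, the function $h(\,\cdot\,,x_0)$ is constant on the curvature spheres tangent to $E_{\varepsilon_1},\dots,E_{\varepsilon_k}$.}
\end{equation}
If $k\geq2$, let $\mu'$ be the common dimension of the $E_{\varepsilon_i\pm\varepsilon_j}$, $i<j\leq k$. Then $\rank H_{\phi_1}=\mu+1+2(k-1)\mu'$, and Proposition \ref{P:phi}(c) gives
\begin{equation}\label{E:mult}
4(k-1)\mu'<\mu.
\end{equation}

In each of three cases, we now find $\pi$ such that any two points of a generic fiber are joined by a chain of the spheres in \eqref{E:const}.

\emph{Case $k=1$.} Here $\mathcal M_1$ is a round sphere in $V_1=\R^{\mu+1}$, and we take the Gram map $\pi(x)=|x|^2$.

\emph{Case $k\geq3$.} Apply (T2). The only irreducible symmetric spaces of rank at least three in which a mirror has total multiplicity greater than $8$ are the Grassmannians and their duals \cite[Chapter X, Table VI]{Hel78}. Hence $V_1=\K^{a\times k}$, with $\mu'=\dim_\R\K$ and $\mu=\mu'(a-k+1)-1$. By \eqref{E:mult}, $a\geq5k-4\geq3k$.

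Write a regular point as $x=YDZ$, where $Y$ is an orthonormal $k$-frame in $\K^a$, $D$ is positive diagonal, and $Z\in\mathrm U(k,\K)$. The spheres in \eqref{E:const} are obtained by moving one column of $Y$ and fixing everything else. The fiber of the Gram map is obtained by moving all of $Y$. Given two frames, choose a third one orthogonal to both. Each of the two can be turned into the third, one column at a time.

\emph{Case $k=2$.} Now $\mathcal M_1$ is an isoparametric hypersurface of a sphere, with four principal curvatures of multiplicities $\mu'$ and $\mu>4\mu'$. By (T3) it comes from a Clifford system, with $l=\mu+\mu'+1<2\mu$ and $q\in\{\mu',\mu\}$. A Clifford system satisfies $2l\geq2^{q/2}$. Since $2^{\mu/2}>4\mu$ for $\mu\geq12$, we have $q=\mu'$. Thus $l>2q+1$. Let $\pi=(t,y)$ be the Clifford map.

Given a regular point $x$, let $P=\sum y_iP_i/|y|$. Split $x=x_++x_-$ according to the $\pm1$-eigenspaces of $P$, each of dimension $l$. Let $\mathcal P$ be the $q$-dimensional space of linear combinations of the $P_i$ that anticommute with $P$. The fiber of $\pi$ through $x$ consists of the pairs $(x'_+,x'_-)$ with
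\[ |x'_\pm|=|x_\pm|,\qquad\scal{P'x'_+,x'_-}=0\quad\text{for all }P'\in\mathcal P. \]
Fixing one component and moving the other gives a sphere of dimension $l-q-1=\mu$. The fixed component lies in the normal space at every point of this sphere, so it is a focal point. These are therefore the spheres in \eqref{E:const}.

Given two points of the fiber, choose $x''_-$ in the $(-1)$-eigenspace, of length $|x_-|$ and orthogonal to $\mathcal Px_+$ and $\mathcal Px'_+$. This is possible because $l>2q$. The required chain is
\[ (x_+,x_-),\quad(x_+,x''_-),\quad(x'_+,x''_-),\quad(x'_+,x'_-). \]

In all three cases, each $h\in A$ is constant on the generic fibers of $\pi\times\mathrm{id}$. By Subsection \ref{SS:constr}, it is a polynomial in $(\pi,x_0)$.

Finally, the radial polynomials are constant on the parallel manifolds of $\mathcal M_1$. On an open set they are thus functions of $\delta_1,\dots,\delta_k$, and so are locally basic. If the leaves are connected, they lie in $A$ by Lemma \ref{L:member}(c).
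\end{proof}

\subsection{Proofs of the remaining results}
\begin{proof}[Proof of Theorem \ref{MT:main}]
Suppose $\dim V>N(g)$. By Theorem \ref{MT:factor} and Lemma \ref{L:constr}, $A$ is a stabilization or a Clifford composition of a Laplacian algebra $A'$ on a space of smaller dimension. This algebra has connected leaves and $g(A')\leq g$. Induct on $\dim V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC:leafspace}]
We may assume that $X$ occurs as a leaf space. Fix one realization, whose algebra has Krull dimension $m$ and is generated in degrees at most $d$. By Lemma \ref{L:metric}, the algebra $A'$ of any realization satisfies $g(A')\leq md+1$. Apply Theorem \ref{MT:main}, with $N(X)=N(md+1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MC:degree}]
By Lemma \ref{L:focal}, $g(A)\leq md+1$. Stabilization preserves the Krull dimension and Clifford composition raises it by one, so (a) follows from Theorem \ref{MT:main}. In (b), Theorem \ref{MT:factor} gives $|x_1|^2\in A$, which forces $V_0=0$. The two alternatives then follow from Theorem \ref{MT:factor} and Lemma \ref{L:constr}, since the radial polynomials of a Gram map generate $\R[V]^{\mathrm U(a,\K)\times\mathrm U(k,\K)}$.
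\end{proof}

\end{document}
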